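# Critical points and dominated splittings in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Crovisier and Pujals proved that a compact invariant set of a surface diffeomorphism has a dominated splitting if and only if it has no critical point, provided all iterates are "far from homotheties". We prove such a criterion in every dimension and for every index, with no non-degeneracy assumption. We also show that if domination fails, then the corresponding singular value gap is at most quadratic along arbitrarily long orbit segments through a single point. We determine the optimal constant in this bound, which is attained by a shear. This strengthens the Bochi–Gourmelon criterion. On surfaces, we prove the dissipation conjecture of Crovisier and Pujals and extend their dichotomy for unstable branches to all dissipative $C^1$ diffeomorphisms of the disk.

## 1. Introduction

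Let $T$ be a homeomorphism of a compact metric space $X$. Let $V\to X$ be a continuous Euclidean vector bundle of rank $d\ge2$, and let $A$ be a *cocycle*, that is, a continuous automorphism of $V$ covering $T$. The main example is $A=Df$ over a compact invariant set of a $C^1$ diffeomorphism. We write $A^n_x:V_x\to V_{T^nx}$ for the iterates, and $A_x[s,t]=A^{t-s}_{T^sx}$ for integers $s\le t$.

For a linear isomorphism $G$ with singular values $\sigma_1\ge\dots\ge\sigma_d$, put
$$m(G)=\sigma_d,\qquad \operatorname{cond}G=\sigma_1/\sigma_d,\qquad \operatorname{gap}_kG=\sigma_k/\sigma_{k+1}\quad(1\le k<d).$$
The cocycle is *$k$-dominated* if there are a continuous invariant splitting $V=F\oplus E$ with $\dim F=k$ and constants $B>0$, $\lambda\in(0,1)$ such that
$$\|A^n_x|_E\|\le B\lambda^n\,m(A^n_x|_F)\qquad(x\in X,\ n\ge0).\tag{1}$$
Being $k$-dominated for every $k$ is equivalent to having a dominated splitting into line bundles [BDV, Appendix B].

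### 1.1 Previous results

For a surface diffeomorphism $f$ and a unit vector $v$, put $g^n(v)=|\det Df^n|/|Df^nv|^2$. Crovisier and Pujals [CP] call $x$ *critical* if some unit vector $v$ at $x$ satisfies $g^n(v)\ge1$ for all $n\in\mathbb Z$. They call $f|_\Lambda$ *far from homotheties* if, for some $\delta>0$, no unit vector over $\Lambda$ satisfies $(1-\delta)^n<g^n(v)<(1+\delta)^n$ for all $n\ge1$. Their main theorem is the following.

> If $f^N|_\Lambda$ is far from homotheties for all $N\ge1$, then the compact invariant set $\Lambda$ has a dominated splitting if and only if it has no critical point.

Earlier versions, for dissipative maps, are due to Pujals and Rodriguez Hertz [PRH] and, in complex dimension two, to Valenzuela [V].

In dimension two the hypothesis can be removed by known means, and we do not claim this as new. A $2\times2$ cocycle with $|\det|=1$ is uniformly hyperbolic unless some unit vector has all its iterates of norm at most $1$. This goes back to Sacker and Sell [SS]; see [DFLY, Theorem 1.2]. One applies it to $Df/|\det Df|^{1/2}$. This reduction is special to dimension two.

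In higher dimension the general criterion is the following. We use it below.

> **Bochi–Gourmelon [BG].** $A$ is $k$-dominated if and only if there are $a,\varepsilon>0$ with $\operatorname{gap}_kA^n_x\ge ae^{\varepsilon n}$ for all $x\in X$ and $n\ge0$.

It asks for an exponential gap, uniformly in $x$, and it does not locate an obstruction at a point. The quantitative version [QTZ] also assumes a uniform exponential gap. The criteria by periodic data [KP, Ba] need a hyperbolic base and a locally constant or bunched cocycle.

### 1.2 Critical points in every dimension

A *flag* at $x$ is an endomorphism $P=v\otimes\phi$ of $V_x$, where $v\in V_x$ and $\phi\in V_x^*$ have norm one and $\phi(v)=0$. Up to sign, it is a line $\mathbb Rv$ inside a hyperplane $\ker\phi$. Put
$$P_n=A^n_x\,P\,(A_x^n)^{-1},\qquad\text{so that}\qquad \|P_n\|=|A^n_xv|\,|\phi\circ(A^n_x)^{-1}|.$$
The number $1/\|P_n\|$ is the expansion of the projective action of $A_x^n$ at $[v]$, transversally to the hyperplane.

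**Definition.** The flag $P$ is *critical* if $\|P_n\|\le1$ for all $n\in\mathbb Z$. The set of points carrying a critical flag is denoted $\operatorname{Crit}$.

For $d=2$ we have $\phi=\pm\det(v,\cdot)$ and $1/\|P_n\|=g^n(v)$. So this is exactly the critical set of [CP].

To separate the indices, let $e_1,\dots,e_d$ be an orthonormal basis of $V_y$ whose images under $A^\ell_y$ are orthogonal, of lengths $\sigma_1\ge\dots\ge\sigma_d$. Call $e_k\otimes e_{k+1}^*$ and $e_{k+1}\otimes e_k^*$ *$k$-th singular flags* of $A^\ell_y$. A flag has *index $k$* if it is a limit of flags $Q^j_{t_j}/\|Q^j_{t_j}\|$, where $Q^j$ is a $k$-th singular flag of some $A^{\ell_j}_{y_j}$, and both $t_j$ and $\ell_j-t_j$ tend to $+\infty$. Let $\operatorname{Crit}_k\subset\operatorname{Crit}$ be the set of points carrying a critical flag of index $k$. All these sets are compact.

**Theorem A.** *For every cocycle, in every dimension:*

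1. *$A$ is $k$-dominated if and only if $\operatorname{Crit}_k=\emptyset$.*
2. *$A$ has a dominated splitting into line bundles if and only if $\operatorname{Crit}=\emptyset$.*

### 1.3 A sharp obstruction on a single orbit

The index of a flag is read from nearby orbit segments. This cannot be avoided. Example 3 gives a three-dimensional cocycle that is not $1$-dominated, although all its critical points lie in a $1$-dominated compact invariant set. Our second theorem gives an obstruction to $k$-domination that is read from one orbit.

Fix $K\ge1$ with $\operatorname{cond}(\wedge^kA_x)\le K$ for all $x$, and put
$$c(K)=K+K^{-1}-2 .$$
An integer interval $[s,t]$ is *$C$-parabolic* at $x$ if
$$\operatorname{gap}_kA_x[s,t]\le C(t-s)^2 .$$
Its length is $t-s$. Let $\operatorname{Par}_k(C,R)$ be the set of points $x$ such that, for every $n\ge1$, some interval containing $0$ and of length in $[n,R^n]$ is $C$-parabolic at $x$.

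**Theorem B.** *For every $C>c(K)$ there is $R=R(K,C)$, independent of the cocycle and of the dimension, such that the following are equivalent.*

1. *$A$ is $k$-dominated.*
2. *For every $x\in X$,*
$$\liminf_{\substack{s\le0\le t\\ t-s\to\infty}}\ \frac{\operatorname{gap}_kA_x[s,t]}{(t-s)^2}>c(K).$$
3. *$\operatorname{Par}_k(C,R)=\emptyset$.*

Condition 2 replaces the exponential gap of [BG] by a quadratic one, and it assumes no uniformity in $x$. The constant $c(K)$ is optimal for every $d$, $k$ and $K>1$ (Example 1). The range $R^n$ cannot be replaced by a subexponential one (Example 2).

Both $\operatorname{Crit}$ and $\operatorname{Par}_k(C,R)$ are defined by closed conditions on finite orbit segments. Hence, like the critical set of [CP], they are compact and vary upper semicontinuously with the cocycle. In particular, an orbit whose $\alpha$- and $\omega$-limit sets are $k$-dominated meets $\operatorname{Par}_k(C,R)$ only finitely many times. This applies to an orbit of homoclinic tangency of a saddle with unstable dimension $k$.

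The proof also applies to representations. Let $\Gamma$ be an infinite group with a finite symmetric generating set and word length $|\cdot|$, and let $\pi:\Gamma\to GL_d(\mathbb R)$ be a representation. By [KLP, BPS], if $\operatorname{gap}_k\pi(\gamma)\ge ae^{\varepsilon|\gamma|}$ for some $a,\varepsilon>0$ and all $\gamma$, then $\Gamma$ is word hyperbolic and $\pi$ is $k$-Anosov. For hyperbolic groups, polynomial gaps were known to give boundary maps, and to give the Anosov property under additional hypotheses [GGKW, Theorem 1.1], [Ts, Corollary 1.2].

**Corollary C.** *Suppose that $\operatorname{cond}(\wedge^k\pi(s))\le K$ for every generator $s$, and that*
$$\liminf_{|\gamma|\to\infty}\frac{\operatorname{gap}_k\pi(\gamma)}{|\gamma|^2}>c(K).$$
*Then $\Gamma$ is word hyperbolic and $\pi$ is $k$-Anosov.*

### 1.4 Dissipative surface diffeomorphisms

An *unstable branch* of a fixed point $p$ is the image of an injective $C^1$ immersion $\gamma$ of $[0,\infty)$ such that $\gamma(0)=p$ and $f\circ\gamma=\gamma\circ h$. Here $h$ is a homeomorphism of $[0,\infty)$ with $h(t)>t$ for $t>0$. The point $p$ need not be hyperbolic.

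**Theorem D.**

1. *Let $f$ be a $C^1$ diffeomorphism of a compact surface, and let $\Lambda$ be a compact invariant set on which $|\det Df|<1$. Then every power of $f$ is far from homotheties on the complement in $\Lambda$ of the basins of the hyperbolic sinks.*
2. *Let $\mathbb D$ be the open disk and $f:\mathbb D\to f(\mathbb D)$ a $C^1$ diffeomorphism with $\overline{f(\mathbb D)}\subset\mathbb D$ and $|\det Df|<1$. Let $\Gamma$ be an unstable branch of a fixed point $p$. Then either $\overline\Gamma$ contains a critical point, or $\overline\Gamma$ is an embedded $C^1$ arc from $p$ to another fixed point, which attracts $\Gamma\setminus\{p\}$. In the second case the arc is normally hyperbolic and normally contracting.*

Part 1 is the conjecture in [CP, §5.1]. It is proved in [CP] when $\sqrt b\,\max_\Lambda\|Df\|+2b<1/2$, where $b=\max_\Lambda|\det Df|$. Part 2 is proved in [CP] for $C^2$ maps that satisfy this inequality and are also mildly dissipative.

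## 2. From a quadratic gap to an exponential gap

Write $\rho(G)=\sigma_2/\sigma_1=\|\wedge^2G\|/\|G\|^2$ and $c=c(K)$.

The plan is as follows. The mixed second difference of $\log\|A[s,t]\|$ is at most about $c\rho$ (Lemma 1). Summing it shows that, if the gap at length $\ell$ exceeds $C\ell^2$, then multiplying two blocks of length $L$ loses a factor of at most about $L^{c/C}$ in norm. When $C>c$, this loss is small enough for the avalanche principle (Lemma 2).

Lemma 1 is modelled on Ptolemy's inequality in the hyperbolic plane.

**Lemma 1.** *Let $a,G,b$ be composable isomorphisms of Euclidean spaces of dimension at least two, with $\operatorname{cond}a\le K$ and $\operatorname{cond}b\le K$. Let $r$ be the largest of $\rho(G),\rho(aG),\rho(Gb),\rho(aGb)$. Then*
$$\left|\log\frac{\|aGb\|\,\|G\|}{\|aG\|\,\|Gb\|}\right|\le c\,r+B_1r^2,$$
*where $B_1$ depends only on $K$.*

*Proof.* Let $D$ denote the logarithm. All implied constants depend only on $K$. Both $\|aGb\|/\|Gb\|$ and $\|aG\|/\|G\|$ lie in $[m(a),\|a\|]$, so $|D|\le\log K$. We may therefore assume that $r$ is small in terms of $K$.

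Multiplying $a$, $G$ or $b$ by a scalar changes nothing. Choose singular bases for $G$, and then suitable orthonormal bases in the target of $a$ and in the source of $b$. After rescaling,
$$G=\begin{pmatrix}1&0\\0&S\end{pmatrix},\qquad a=\begin{pmatrix}1&\xi^{\mathsf T}\\0&\alpha\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\ \eta&\beta\end{pmatrix},$$
with $\|S\|\le r$ and $\|a\|,\|b\|\le K$. Then
$$aG=\begin{pmatrix}1&\xi^{\mathsf T}S\\0&\alpha S\end{pmatrix},\quad Gb=\begin{pmatrix}1&0\\S\eta&S\beta\end{pmatrix},\quad aGb=\begin{pmatrix}1+\xi^{\mathsf T}S\eta&\xi^{\mathsf T}S\beta\\ \alpha S\eta&\alpha S\beta\end{pmatrix}.$$

Each of $G,aG,Gb,aGb$ has the form $H=\begin{pmatrix}1+x&y^{\mathsf T}\\z&W\end{pmatrix}$ with $x,y,z,W=O(r)$. Expanding to first order gives
$$\exp\begin{pmatrix}0&z^{\mathsf T}\\-z&0\end{pmatrix}\,H\,\exp\begin{pmatrix}0&-y^{\mathsf T}\\y&0\end{pmatrix}=\begin{pmatrix}1+x&0\\0&W\end{pmatrix}+O(r^2).$$
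The two exponentials are orthogonal, and singular values are $1$-Lipschitz. Hence $\sigma_1(H)=1+x+O(r^2)$ and $\sigma_2(H)=\|W\|+O(r^2)$. It follows that
$$D=\xi^{\mathsf T}S\eta+O(r^2),\qquad r':=\max\{\|S\|,\|\alpha S\|,\|S\beta\|,\|\alpha S\beta\|\}\le r+O(r^2).\tag{2}$$

Let $z$ be a unit vector orthogonal to the first basis vector. The restriction of $a$ to the plane spanned by these two vectors has, in orthonormal bases, the matrix $\begin{pmatrix}1&\xi^{\mathsf T}z\\0&|\alpha z|\end{pmatrix}$. Its condition number is at most $K$. For a $2\times2$ matrix, the sum of the squared entries divided by $|\det|$ equals $\operatorname{cond}+\operatorname{cond}^{-1}$. Therefore
$$1+(\xi^{\mathsf T}z)^2+|\alpha z|^2\le(K+K^{-1})|\alpha z|,$$
and so $(\xi^{\mathsf T}z)^2\le c|\alpha z|$. The same argument applies to $b^{\mathsf T}$. By homogeneity, for all $z$,
$$(\xi^{\mathsf T}z)^2\le c\,|z|\,|\alpha z|,\qquad(\eta^{\mathsf T}z)^2\le c\,|z|\,|\beta^{\mathsf T}z|.\tag{3}$$

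Apply the second inequality to $z=W^{\mathsf T}y$ with $|y|=1$. This gives $|W\eta|^2\le c\|W\|\|W\beta\|$ for every matrix $W$. Taking $W=S$ and $W=\alpha S$, we get $|S\eta|\le\sqrt c\,r'$ and $|\alpha S\eta|\le\sqrt c\,r'$. The first inequality in (3), with $z=S\eta$, now gives $|\xi^{\mathsf T}S\eta|\le cr'$. Together with (2), this proves the lemma. ∎

The next lemma is a weak form of the avalanche principle of Goldstein and Schlag [GS]; see [DK] for higher dimensions. We include the short proof.

**Lemma 2.** *Let $0<\theta\le1$ and $r\le\theta^2/36$. Let $G_1,\dots,G_N$ be composable isomorphisms with $\rho(G_i)\le r$ and $\|G_{i+1}G_i\|\ge\theta\|G_{i+1}\|\|G_i\|$. Then $\rho(G_N\cdots G_1)\le 9^{-(N-1)}r$.*

*Proof.* Normalize so that $\|G_i\|=1$. Write $G_i=u_iw_i^{\mathsf T}+S_i$, where $u_i,w_i$ are unit vectors, $S_iw_i=0$, $u_i^{\mathsf T}S_i=0$ and $\|S_i\|\le r$. Since
$$G_{i+1}G_i=\langle w_{i+1},u_i\rangle u_{i+1}w_i^{\mathsf T}+u_{i+1}w_{i+1}^{\mathsf T}S_i+S_{i+1}G_i,$$
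we have $|\langle w_{i+1},u_i\rangle|\ge\theta-2r\ge7\theta/8$.

Suppose that a vector $z$ satisfies $\mu:=|\langle w_i,z\rangle|\ge\theta|z|/2$. Then $|S_iz|\le2r\mu/\theta\le\theta\mu/8$, so $\mu\le|G_iz|\le9\mu/8$. If $i<N$, then also
$$|\langle w_{i+1},G_iz\rangle|\ge3\theta\mu/4\ge\theta|G_iz|/2 .$$
Induction, starting from $z=w_1$, gives $\|G_N\cdots G_1\|\ge(\theta/2)^{N-1}$. On the other hand, $\|\wedge^2(G_N\cdots G_1)\|\le r^N$. Hence $\rho(G_N\cdots G_1)\le r(4r/\theta^2)^{N-1}\le 9^{-(N-1)}r$. ∎

Now consider a finite sequence of isomorphisms $A_t:V_t\to V_{t+1}$ between Euclidean spaces indexed by an integer interval $J$. Assume $\operatorname{cond}(\wedge^kA_t)\le K$. Put $A[s,t]=A_{t-1}\cdots A_s$, and define $C$-parabolic subintervals of $J$ as before.

**Proposition 3.** *For every $C>c$ there is an integer $R_0=R_0(K,C)\ge2$ with the following property. Let $n\ge1$ and $L=R_0^n$. Suppose that no subinterval of $J$ with length in $[n,4L]$ is $C$-parabolic. Then every $[s,t]\subset J$ of length $\ell\ge L$ satisfies*
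$$\operatorname{gap}_kA[s,t]\ge CL^2\,9^{\lfloor\ell/L\rfloor-1}.\tag{4}$$
*Moreover, no subinterval of $J$ of length at least $n$ is $C$-parabolic.*

*Proof.* Since $\operatorname{gap}_kG=1/\rho(\wedge^kG)$, we may replace $A_t$ by $\wedge^kA_t$ and assume $k=1$. Put $\tau=c/C<1$ and $\Phi(s,t)=\log\|A[s,t]\|$. Define
$$\Delta(s,j,t)=\Phi(s,j)+\Phi(j,t)-\Phi(s,t),$$
$$D(p,q)=\Phi(p-1,q+1)+\Phi(p,q)-\Phi(p-1,q)-\Phi(p,q+1).$$
Since $\Phi(j,j)=0$, telescoping in both variables gives
$$\Delta(s,j,t)=-\sum_{s<p\le j}\ \sum_{j\le q<t}D(p,q).\tag{5}$$

Suppose that $j-s$ and $t-j$ lie in $[L,2L]$. Note that $L\ge n$. The terms of (5) with $p>j-n$ and $q<j+n$ contribute $\Delta(j-n,j,j+n)$. This is at most $\log\operatorname{cond}A[j,j+n]\le n\log K$.

Every other term has $i:=q-p\ge n$, and the four intervals occurring in $D(p,q)$ have lengths in $[i,4L]$. By hypothesis, each of them has $\rho<1/(Ci^2)$. Lemma 1, with $G=A[p,q]$, $a=A_q$ and $b=A_{p-1}$, gives
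$$|D(p,q)|\le\tau i^{-2}+B_1C^{-2}i^{-4}.$$
At most $i+1$ terms have a given value of $i$. Thus
$$\Delta(s,j,t)\le n\log K+\sum_{i=1}^{4L}(i+1)\big(\tau i^{-2}+B_1C^{-2}i^{-4}\big)\le n\log K+\tau\log L+B_2,\tag{6}$$
where $B_2\ge0$ depends only on $K$ and $C$.

Put $\theta=e^{-B_2}K^{-n}L^{-\tau}$ and $r=1/(CL^2)$. Then
$$r/\theta^2=C^{-1}e^{2B_2}\big(K/R_0^{1-\tau}\big)^{2n}.$$
Because $\tau<1$, we can choose $R_0$ so that this is at most $1/36$ for all $n\ge1$.

Cut an interval of length $\ell\ge L$ into $N=\lfloor\ell/L\rfloor$ consecutive blocks with lengths in $[L,2L]$. Each block has $\rho\le r$. By (6), adjacent blocks satisfy the norm condition of Lemma 2. That lemma gives (4).

Finally, if $\ell>4L$, then $N\ge4$ and $9^{N-1}>(N+1)^2>(\ell/L)^2$. So the interval is not $C$-parabolic. ∎

## 3. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Put $R(K,C)=4R_0(K,C)$. If $A$ is $k$-dominated, the gap grows exponentially, so conditions 2 and 3 hold.

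Assume that $A$ is not $k$-dominated. Proposition 3 has two consequences, valid for every $C'>c$ and $n\ge1$.

* **(a)** At some point of $X$ there is a $C'$-parabolic interval of length at least $n$. Otherwise (4) would give a uniform exponential gap, and [BG] would give domination.
* **(b)** Every $C'$-parabolic interval of length at least $n$ contains a $C'$-parabolic interval with length in $[n,R(K,C')^n]$.

Let $C_1\ge C_2\ge\cdots$ be numbers larger than $c$, and fix $N$. By (a), there is a $C_N$-parabolic interval of length at least $N$. A $C_n$-parabolic interval is also $C_{n-1}$-parabolic, so we can apply (b) repeatedly. We obtain nested intervals $J_N\supset\dots\supset J_1$ along one orbit such that
$$J_n\text{ is }C_n\text{-parabolic, with length in }[n,R(K,C_n)^n].\tag{7}$$
Move the base point along its orbit so that $0\in J_1$, and call the resulting point $x_N$.

Let $x$ be an accumulation point of $(x_N)$. For each $n$ there are only finitely many possibilities for $J_n$, and being $C_n$-parabolic is a closed condition on the base point. Hence, for every $n$, some interval containing $0$ satisfies (7) at $x$.

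With $C_n=C$ we get a point of $\operatorname{Par}_k(C,R)$, so condition 3 fails. With $C_n=c+1/n$ we get a point at which the lower limit in condition 2 is at most $c$, so condition 2 fails. ∎

*Proof of Corollary C.* Choose $C>c$ and $n$ such that $\operatorname{gap}_k\pi(\gamma)>C|\gamma|^2$ whenever $|\gamma|\ge n$. Subwords of geodesic words are geodesic. So Proposition 3 applies to the images of the letters of any geodesic word, and (4) gives a gap that is exponential in $|\gamma|$. The result of [KLP, BPS] quoted in §1.3 concludes the proof. ∎

## 4. Proof of Theorem A

**If $A$ is not $k$-dominated, then $\operatorname{Crit}_k\ne\emptyset$.** We use the classical device of recentring an orbit at its maximum, as in [SS]. The new point is to apply it to a pair of flags whose product is a projection.

Fix $C>c$. By (a) in §3, there are points $y$ and arbitrarily large $\ell$ with $1\le\operatorname{gap}_kA_y^\ell\le C\ell^2$. Let $Q'=e_k\otimes e_{k+1}^*$ and $Q''=e_{k+1}\otimes e_k^*$ be $k$-th singular flags of $A^\ell_y$. Then
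$$\|Q'_\ell\|=\operatorname{gap}_kA^\ell_y=\|Q''_\ell\|^{-1}.$$
The product $Q'Q''=e_k\otimes e_k^*$ is a nonzero projection, and so are its conjugates. Therefore $\|Q'_t\|\,\|Q''_t\|\ge1$ for every $t$. Hence for one of the two flags, which we call $Q$, the function $u(t)=\log\|Q_t\|$ satisfies
$$u(0)=0,\qquad u(\lfloor\ell/2\rfloor)\ge0,\qquad u(\ell)\le\log(C\ell^2).$$
Also $|u(t+1)-u(t)|\le\log\kappa$, where $\kappa=\max_x\operatorname{cond}A_x$.

Put $\delta(t)=\min(t,\ell-t)$, and let $t_*$ maximize $u(t)+\ell^{-1/2}\delta(t)$ on $\{0,\dots,\ell\}$. Then
$$\ell^{-1/2}\lfloor\ell/2\rfloor\le u(t_*)+\ell^{-1/2}\delta(t_*)\le\log(C\ell^2)+(1+\log\kappa)\,\delta(t_*).$$
So $\delta(t_*)\to\infty$ as $\ell\to\infty$. By maximality,
$$u(t_*+i)-u(t_*)\le\ell^{-1/2}|i|\qquad\text{for }|i|\le\delta(t_*).$$
Let $P$ be an accumulation point of the flags $Q_{t_*}/\|Q_{t_*}\|$ as $\ell\to\infty$. Then $P$ has index $k$, and $\|P_i\|\le1$ for all $i\in\mathbb Z$.

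**If $A$ is $k$-dominated, then $\operatorname{Crit}_k=\emptyset$.** Let $V=F\oplus E$ satisfy (1). Let $G=A^\ell_y$, with singular bases $Ge_i=\sigma_iu_i$. The min–max principle gives $\sigma_k\ge m(G|_F)$ and $\sigma_{k+1}\le\|G|_E\|$. Hence, for unit vectors $z\in E_y$ and $z'\in F_{T^\ell y}$,
$$|\langle z,e_k\rangle|\le|Gz|/\sigma_k\le B\lambda^\ell,\qquad|\langle z',u_{k+1}\rangle|\le\sigma_{k+1}|G^{-1}z'|\le B\lambda^\ell.$$
So for large $\ell$, the vector $e_k$ is almost orthogonal to $E$, and $u_{k+1}$ is almost orthogonal to $F$.

Let $t$ and $\ell-t$ tend to $+\infty$. By (1), the direction of $A^te_k$ approaches $F$. Likewise the direction of $A^te_{k+1}$, which is that of $A^{t-\ell}u_{k+1}$, approaches $E$. Both convergences are uniform in $y$.

The dual cocycle $\phi\mapsto\phi\circ A^{-1}$ is $(d-k)$-dominated, with the annihilator $F^\circ$ dominating $E^\circ$. Its singular vectors in positions $d-k$ and $d-k+1$ are $e_{k+1}^*$ and $e_k^*$. By the same argument, the directions of their iterates approach $F^\circ$ and $E^\circ$ respectively. Thus every flag $P=v\otimes\phi$ of index $k$ satisfies
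$$v\in F\subset\ker\phi\qquad\text{or}\qquad v\in E\subset\ker\phi .$$

For any $z\neq0$ we have $\|P_n\|\ge|\phi(z)|\,|A^nv|/|A^nz|$. In the first case, take $z\in E$ with $\phi(z)\ne0$ and let $n\to+\infty$. In the second, take $z\in F$ with $\phi(z)\ne0$ and let $n\to-\infty$. In both cases $\|P_n\|\to\infty$, so $P$ is not critical. This proves part 1.

**Part 2.** If $\operatorname{Crit}=\emptyset$, then part 1 gives $k$-domination for every $k$.

Conversely, let $V=V^1\oplus\dots\oplus V^d$ be a dominated splitting into lines, and suppose that $P$ is a critical flag. The projections onto the $V^i$ are uniformly bounded and commute with $A$. So each component of $P$ in $\operatorname{Hom}(V^j,V^i)$ has a bounded orbit. If $i\ne j$, a nonzero component would grow exponentially in one time direction. Hence $P$ is diagonal. Since $P^2=0$, it follows that $P=0$, a contradiction. ∎

## 5. Sharpness

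**Example 1: the constant $c(K)$ is optimal.** Let $K>1$ and $0<a^2<c(K)$. Over a fixed point, take
$$A=\lambda I_{k-1}\oplus\begin{pmatrix}1&a\\0&1\end{pmatrix}\oplus\lambda^{-1}I_{d-k-1}.$$
The shear has singular values $\kappa^{\pm1/2}$ with $c(\kappa)=a^2$ and $1<\kappa<K$. For $\lambda=1$ we have $\operatorname{cond}(\wedge^kA)=\kappa$. Fix $\lambda>1$ so close to $1$ that $\operatorname{cond}(\wedge^kA)\le K$. Then $\operatorname{gap}_kA^n\sim a^2n^2$, and $A$ is not $k$-dominated.

So $c(K)$ cannot be decreased in Theorem B. For $d=2$ we may take $a^2=c(K)$, which shows that the inequality must be strict.

**Example 2: an exponential range of lengths is needed.** Let $b(t)$ be $4n$-periodic, equal to $2$ on $[0,n)$, to $1$ on $[n,3n)$, and to $1/4$ on $[3n,4n)$. Over a periodic orbit of period $4n$, put
$$A_t(y,z_1,z_2,w)=\big(y,\ b(t)z_1+y,\ b(t+2n)z_2+y,\ w\big).$$
The condition numbers are bounded independently of $n$. The return map has eigenvalues $1,1,2^{-n},2^{-n}$, so the cocycle is not $1$-dominated.

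Let $t-s\ge4n$. On the hyperplane $y=0$ the map $A[s,t]$ has norm at most $1$, so $\sigma_2\le1$. Now follow the vector $(1,0,0,0)$ from time $s$. From time $s+1$ on, both $z_i$ are at least $1$. One of $t$ and $t+2n$ lies in $[n,3n]$ modulo $4n$. Within the last $3n$ steps, the corresponding $z_i$ has been at least doubled $n$ times in a row, and it has not decreased since. Hence $\sigma_1\ge2^n$.

Therefore no interval with length in $[4n,(2^n/C)^{1/2})$ is $C$-parabolic. So $R^n$ in the definition of $\operatorname{Par}_k$ cannot be replaced by a function $e^{o(n)}$ depending only on $K$ and $C$.

**Example 3: critical orbits alone do not determine $k$-domination.** Let $\varepsilon_1,\varepsilon_2,\varepsilon_3$ be the standard basis of $\mathbb Z^3$. We use six letters $[ij]$, $i\ne j$. The letter $[ij]$ has *colour* $i$ and stands for the step $\varepsilon_i-\varepsilon_j$. It acts on $\mathbb R^3$ by $\exp\operatorname{diag}(\varepsilon_i-\varepsilon_j)$. A word is then a path in $\mathbb Z^3$, whose vertices we regard as positions in the word.

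Let $\Pi$ be the concatenation, over the six permutations $(i,j,l)$ of $(1,2,3)$, of the loops
$$[ij]^3\,[lj]\,[li]\,[jl]^2\,[ji]^2 .$$
Call the vertex between $[lj]$ and $[li]$ a *peak*. There $x_i-x_j=7$, and the colour does not change. At every vertex other than a peak, all coordinate differences are at most $6$.

Let $W_0$ be the empty word. Obtain $W_{n+1}$ from $\Pi$ by repeating each letter $L_n=2|W_n|+n+1$ times, and by inserting $W_n$ at every vertex of $\Pi$ that is not a peak, including both ends. Each $W_n$ is a loop.

Let $X$ be the subshift of sequences all of whose finite subwords occur in some $W_n$, with the cocycle given by the letter at position $0$. Each $W_n$ occurs in the interior of $W_{n+1}$, hence in a point of $X$. The product along $W_n$ is the identity, so the cocycle is not $1$-dominated.

Call a vertex of $W_n$ *special* if it is an end or a change of colour. A special vertex of $W_{n+1}$ is a special vertex of an inserted copy of $W_n$. Measured from the start of $W_{n+1}$, each difference $x_i-x_j$ with $i\ne j$ is at most $6L_n+2|W_n|$ on these copies, and equals $7L_n$ at one peak. By induction, every special vertex of $W_N$ has the following property for each $n<N$: within $|W_{n+1}|$ steps there is a vertex at which $x_i-x_j$ is larger by at least $n+1$.

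Thus, along any point of $X$ with a change of colour, all six differences $x_i-x_j$ are unbounded above. The $(i,j)$ entry of $P_t$ is $e^{x_i(t)-x_j(t)}P_{ij}$, and every flag has a nonzero off-diagonal entry. So such a point is not critical.

All critical points therefore lie in the compact invariant set of one-coloured sequences. This set is $1$-dominated, because on sequences of colour $i$ the $i$-th axis dominates the other two.

## 6. Proof of Theorem D

**Part 1.** Let $\Lambda'$ be the complement in $\Lambda$ of the basins of the hyperbolic sinks. It is compact and invariant. Put $b=\max_\Lambda|\det Df|<1$ and $\varphi=f^N$.

Suppose that $\varphi|_{\Lambda'}$ is not far from homotheties. Letting $\delta\to0$ and using compactness, we find $x\in\Lambda'$ and a unit vector $v$ at $x$ with
$$|D\varphi^nv|^2=|\det D_x\varphi^n|\qquad\text{for all }n\ge0 .$$
At $\varphi^i(x)$, choose an orthonormal frame whose first vector is $D\varphi^iv/|D\varphi^iv|$. In these frames,
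$$D_{\varphi^ix}\varphi=|\det D_{\varphi^ix}\varphi|^{1/2}\begin{pmatrix}1&t_i\\0&\pm1\end{pmatrix},$$
where the $t_i$ are bounded. Hence, for all $i,n\ge0$,
$$\|D_{\varphi^ix}\varphi^n\|\le\big(1+n\sup_j|t_j|\big)\,b^{Nn/2}.$$

Fix $n$ such that the right side is at most $1/4$, and put $\psi=\varphi^n$. By uniform continuity, there is $r>0$ such that the closed balls $\overline B(\psi^ix,r)$, $i\ge0$, are convex and $\|D\psi\|\le1/2$ on each of them. In particular $\psi$ maps each ball into the next.

Choose $i\ge0$ and $j\ge1$ with $d(\psi^{i+j}x,\psi^ix)\le r/2$. Then $\psi^j$ maps $\overline B(\psi^ix,r)$ into itself, with $\|D\psi^j\|\le1/2$. Its fixed point is a hyperbolic sink whose basin contains $x$. This contradicts $x\in\Lambda'$.

**Part 2.** The set $X=\overline\Gamma$ is compact and $f(X)=X$. Suppose that it contains no critical point. By Theorem A it has a dominated splitting $F\oplus E$. Put $b=\max_X|\det Df|<1$. The angle between $E$ and $F$ is bounded below, so $\|Df^n|_E\|\,\|Df^n|_F\|=O(b^n)$. Together with (1), this shows that $E$ is uniformly contracted.

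*The branch is tangent to $F$.* At $p$, the tangent to $\Gamma$ is an eigendirection with eigenvalue $h'(0)\ge1$, so it equals $F_p$. The backward iterates of any other tangent line to $\Gamma$ converge to $F_p$. The backward iterates of a line different from $F$ approach $E$. So $\Gamma$ is tangent to $F$ everywhere.

*The set $X$ does not separate the plane.* Let $\widehat X$ be the union of $X$ and the bounded components of its complement. If $U\supset X$ is a simply connected domain, then $\widehat X$ is the union of $X$ and the components of $U\setminus X$ that are relatively compact in $U$. Applying this to $\mathbb D$ and to $f(\mathbb D)$ gives $f(\widehat X)=\widehat X$. Since $|\det Df|<1$, the compact set $\widehat X$ has zero area. So $\widehat X=X$.

*The branch has finite length.* By the Borsuk–Eilenberg theorem, a continuous map from a non-separating compact subset of the plane to a circle lifts to $\mathbb R$. So $F_x=\mathbb Re^{i\vartheta(x)}$ for a continuous function $\vartheta:X\to\mathbb R$. Choose a smooth function $\tilde\vartheta:\mathbb R^2\to\mathbb R$ with $|\tilde\vartheta-\vartheta|<\pi/4$ on $X$. The vector field $ie^{i\tilde\vartheta}$ defines a nonsingular foliation of the plane, transverse to $F$ on $X$. By a classical consequence of the Poincaré–Bendixson theorem, a curve transverse to a nonsingular foliation of the plane meets each leaf at most once.

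Reparametrize $\gamma$ by arc length. After adding $\pi$ to $\vartheta$ if necessary, we have $\gamma'=e^{i\vartheta\circ\gamma}$. If the length were infinite, there would be times $t_j\to\infty$ with $\gamma(t_j)\to z\in X$. The curve is uniformly transverse to the leaves, so in a flow box at $z$ it would cross the leaf through $z$ near each time $t_j$, for large $j$. This is impossible.

Hence the length is finite, and $\gamma$ extends continuously to a compact interval. The equation $\gamma'=e^{i\vartheta\circ\gamma}$ shows that the extension is $C^1$ and tangent to $F$. It is transverse to the foliation, so it is injective. Thus $X$ is an embedded $C^1$ arc from $p$ to a point $q\ne p$.

Since $h^n(t)\to\infty$ for $t>0$, every point of $\Gamma\setminus\{p\}$ converges to $q$, and $q$ is fixed. The arc is tangent to $F$ and $E$ is uniformly contracted, so the arc is normally hyperbolic and normally contracting. ∎
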